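# The optimal mixing exponent for locally Hamiltonian flows with saddle loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ravotti proved that a typical locally Hamiltonian flow with saddle loops mixes on each minimal component at rate $(\log t)^{-\gamma}$ for some $\gamma>0$, and asked for the optimal rate. We prove upper and lower bounds showing that the optimal exponent is $\min\{1,2-2\lambda\}$. Here $\lambda$ is the second Kontsevich–Zorich exponent of the component, and $\lambda=0$ in genus one. In particular, the optimal exponent is $1$ in genus one and two.

## 1. Introduction

Let $M$ be a compact connected oriented surface with a smooth area form $\omega$. A smooth closed 1-form $\eta$ defines a locally Hamiltonian flow $\phi_t$. We consider Morse forms with at least one saddle loop homologous to zero. *Typical* has the same meaning as in [R, Theorem 3.2]: $\eta$ belongs to the open dense set defined there, on which return times have asymmetric singularities, and avoids a set that is null in period coordinates.

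Let $M'$ be a minimal component with normalized area $\mu$, and put
$$\operatorname{Cor}_t(g,h)=\int (g\circ\phi_t)\,h\,d\mu-\int g\,d\mu\int h\,d\mu .$$

**Previous results.** Mixing is due to Sinai and Khanin [SK], Ulcigrai [U] and Ravotti [R]. The best rates I know of are the following.

* On the torus with one saddle, the argument of [SK] gives $O((\log t)^{-\gamma})$ for indicators of flow boxes and every $\gamma<1/4$ (see [L, §1]).
* In every genus, [R] gives $O((\log t)^{-\gamma})$ for an unspecified $\gamma>0$ and $C^1$ observables supported away from the saddles.
* Lorenzo-Laguno [L, Theorem A] uses time-dependent observables to show that a bound uniform in the $C^1$ norms cannot have exponent greater than $2$. On the torus with one saddle, [L, Theorem B] gives the lower bound $c/\log t$ for boxes along a sequence of times.

The optimal exponent was therefore known only to lie in $[1/4,1]$ for boxes on the torus, with a wider gap in higher genus.

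**The new result.** If $M'$ has genus one, put $\lambda=0$. Otherwise let $\lambda$ be the second Kontsevich–Zorich exponent of the principal stratum $\mathcal H(1,\dots,1)$ in the genus of $M'$. In that case $0<\lambda<1$ by [F]. Set
$$\gamma_*=\min\{1,\;2-2\lambda\}.$$
Let $\mathcal O$ be the space of bounded functions of bounded variation on $M$ that are $C^1$ near the saddles. It contains $C^1(M)$ and the indicators of flow boxes.

**Theorem A.** *For a typical flow and each minimal component $M'$, the following hold as $t\to\infty$.*

**(a)** *For all $g,h\in\mathcal O$ and $\varepsilon>0$,*
$$\operatorname{Cor}_t(g,h)=O\big((\log t)^{-\gamma_*+\varepsilon}\big).$$
*If $\lambda<1/2$, in particular in genus one, then $\operatorname{Cor}_t(g,h)=O\big((\log\log t)^3/\log t\big)$.*

**(b)** *There is a smooth $g$ with $\limsup\,(\log t)\operatorname{Cor}_t(g,g)>0$.*

**(c)** *If $\lambda>0$, there is a smooth $g$ with $\limsup\,(\log t)^{2-2\lambda+\varepsilon}\operatorname{Cor}_t(g,g)=\infty$ for every $\varepsilon>0$.*

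*The functions in (b) and (c) have mean zero and compact support in the interior of $M'$, away from the saddles.*

Thus $\gamma_*$ is the optimal exponent, even for fixed $C^\infty$ observables. In genus two $\lambda=1/2$ by [B], so $\gamma_*=1$. In genus three the numerical value $\lambda\approx0.55$ from [KZ] gives $\gamma_*\approx0.90$.

The theorem determines the exponent but not the exact order. A factor $(\log\log t)^3$ separates the bounds in genus one, and a factor $(\log t)^{o(1)}$ in higher genus.

**Method and credits.** For the upper bound we integrate coboundaries by parts, as in [FU, FFK]. Convexity lets us do this once per continuity interval, rather than on short pieces. A dyadic decomposition in the flow direction then exploits the equidistribution of both observables, which produces the factor $2$ in $2-2\lambda$.

Part (b) comes from a minimum of the Birkhoff sums of the roof. Convexity is also the source of the torus lower bound in [L]. Part (c) combines deviations of ergodic averages with a rigidity argument in the spirit of Katok [K].

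## 2. Special flows

Let $T$ be an interval exchange (IET) of $I=[0,1)$ with $d\ge2$ intervals and irreducible permutation. Let $\Sigma=\{a_1,\dots,a_{d-1}\}$ be the set of interior endpoints of the intervals. Write
$$\delta(x)=\operatorname{dist}(x,\Sigma),\qquad S_n\psi=\sum_{0\le i<n}\psi\circ T^i,\qquad \|\psi\|_{BV}=\sup|\psi|+\operatorname{Var}\psi .$$
Let $\theta_1>\theta_2\ge\dots\ge\theta_d$ be the Lyapunov exponents of the Zorich cocycle of the Rauzy class of $T$. Put $\lambda=\max(\theta_2,0)/\theta_1\in[0,1)$.

An *asymmetric roof* is a function $f\in C^2([0,1]\setminus\Sigma)$ with $m:=\inf f>0$, $\int f=1$, and
$$\lim_{u\downarrow0}u^2f''(a_j\pm u)=C_j^\pm\in(0,\infty),\qquad \kappa:=\sum_j(C_j^--C_j^+)\ne0. \tag{1}$$
Integrating gives
$$f\le C\log(2/\delta),\quad |f'|\le C/\delta,\quad -C\le f''\le C/\delta^2,\quad uf'(a_j\pm u)\to\mp C_j^\pm. \tag{2}$$
Throughout, $C$ and $c$ are positive constants that may change from line to line.

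The special flow $\phi_t$ moves upward at unit speed in $X=\{(x,y):0\le y<f(x)\}$, with $(x,f(x))$ identified with $(Tx,0)$. It preserves Lebesgue measure $\mu$. Write
$$U_tg=g\circ\phi_t,\qquad \mathcal Ig(x)=\int_0^{f(x)}g(x,y)\,dy,$$
and let $X^\circ=\{(x,y):x\in(0,1)\setminus\Sigma,\ 0<y<f(x)\}$.

Call a bounded function $g$ on $X$ *regular* if there is $C$ such that, for every small $r>0$, some $\tilde g\in C^1(X^\circ)$ satisfies
$$\|\tilde g\|_\infty\le C,\quad \|g-\tilde g\|_1\le Cr,\quad \sup_{\delta(x)\ge r}|\nabla\tilde g|\le r^{-C},\quad \|1_{\{\delta\ge r\}}\mathcal I\tilde g\|_{BV}\le C\log\tfrac1r. \tag{3}$$
Regular functions form a vector space containing the constants and $C_c^1(X^\circ)$.

**Theorem B.** *For every irreducible permutation, almost every $T$ and every asymmetric roof, statement (a) holds for all regular $g,h$. Statements (b) and (c) hold with mean-zero functions $g\in C_c^\infty(X^\circ)$.*

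*Proof that Theorem B implies Theorem A.* We use the representation in [R, §3.1]. After rescaling time by a constant, the flow on $M'$ is a special flow over an IET. Its roof is smooth off $\Sigma$ and has asymmetric logarithmic singularities on $\Sigma$. Every full-measure condition on IETs holds for typical flows. The map $(x,y)\mapsto\phi_y(x)$ is a diffeomorphism of $X^\circ$ onto an open set of full measure in $M'$.

The translation surfaces suspending $T$ have a simple zero for each interior saddle and a marked point for each boundary loop. Marked points contribute only zero Lyapunov exponents. Hence the two definitions of $\lambda$ agree.

It remains to check the limits in (1) and the regularity of functions in $\mathcal O$. Near a saddle, choose coordinates with $\eta=d(\xi_1\xi_2)$ and $\omega=V\,d\xi_1\wedge d\xi_2$, where $V>0$. For $x$ near $a_j$, the orbit of $x$ up to its first return crosses a small square $|\xi_i|\le\rho$ once or twice. It does so at a level $|\xi_1\xi_2|=v$ proportional to $\delta(x)$. The remaining arcs, and the orbits of points far from $\Sigma$, form finitely many smooth families of bounded duration.

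Up to symmetry, the integral of $g\in\mathcal O$ along a crossing is $\mathcal J(v)=\int_{v/\rho}^{\rho}G(\xi,v/\xi)\,d\xi/\xi$, where $G=gV$. Differentiating,
$$v\mathcal J'(v)=-G(v/\rho,\rho)+\int_{v/\rho}^{\rho}\partial_2G(v/s,s)\,ds .$$
Thus $\mathcal J'=O(1/v)$. For $g=1$, the right side tends to $-V(0,0)$ and has derivative $O(\log(1/v))$. Hence $v^2\mathcal J''\to V(0,0)$, which gives (1).

Now mollify $g$ at scale $r$ outside a fixed neighbourhood of the saddles. This gives $\tilde g\in C^1(M)$, equal to $g$ near the saddles, with
$$\|\tilde g\|_\infty+\|\tilde g\|_{W^{1,1}}\le C,\qquad \|\tilde g\|_{C^1}\le C/r,\qquad \|g-\tilde g\|_1\le Cr .$$
The gradient bound in (3) follows from $\|D\phi_y\|\le Ce^{Cy}$ and $y\le C\log(1/r)$. In the last bound of (3), the crossings contribute $O(\log(1/r))$ and the arcs of bounded duration contribute $O(1)$. ∎

## 3. Properties of typical interval exchanges

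We use the following facts about Rauzy–Veech induction; see [Vi] for background. At each stage, $I$ is partitioned into the floors of $d$ towers. Their heights $q_j$ and widths $\ell_j$ satisfy $\sum q_j\ell_j=1$.

* Zorich's acceleration has an ergodic invariant probability measure equivalent to Lebesgue measure. Its matrices are log-integrable, and $\theta_1>\max(\theta_2,0)$ [Z1].
* Conditionally on a finite Rauzy path, the normalized width vector has density proportional to $\langle q,\ell\rangle^{-d}$ on the simplex. Almost every IET is determined by its infinite path [Ve].
* For almost every $T$ there is a sequence of stages at which all ratios $q_i/q_j$ and $\ell_i/\ell_j$ are bounded. Along it the heights grow at least exponentially, and by a factor $O(l^2)$ from the $l$-th stage to the next ([U, Proposition 3.2]; [R, Theorem 4.2, Corollary 4.3]).

The next lemma refines the deviation estimates of [Z2]. Its part (iii) uses approximation by step functions as in [MMY].

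**Lemma 1.** *For almost every $T$, the following hold.*

(i) *For every $\varepsilon>0$, every $n\ge1$ and every $\psi$ supported in an interval $Y\subset I$,*
$$\sup\Big|S_n\psi-n\int\psi\Big|\le C_\varepsilon\|\psi\|_{BV}\,n^\varepsilon(1+n|Y|)^\lambda .$$

(ii) *$S_n1_Y\le C(n|Y|+\log^2n)$ for all intervals $Y$ and all $n\ge2$.*

(iii) *If $\lambda>0$, there are a mean-zero $\zeta\in C_c^\infty((0,1)\setminus\Sigma)$ and integers $R_k$ with $\log R_k\sim\theta_1k$ and $\|S_{R_k}\zeta\|_2\ge R_k^{\lambda-o(1)}$.*

*Proof.* Let $Z_k$ be the Zorich matrices and $B_k=Z_{k-1}\cdots Z_0$, so that $q^{(k)}=B_k(1,\dots,1)^{\mathsf T}$ and $\ell^{(0)}=B_k^{\mathsf T}\ell^{(k)}$. We use the sum of the entries as matrix norm. Integrability gives $\|Z_k\|=e^{o(k)}$, and $\max_jq_j^{(k)}\asymp\|B_k\|=e^{\theta_1k+o(k)}$.

By the ergodic theorem, blocks of matrices with positive product occur within distance $o(k)$ on both sides of $k$. Hence $\min q^{(k)}\ge\max q^{(k-o(k))}$ and $\min\ell^{(k)}\ge\max\ell^{(k+o(k))}$. Together with $\sum q_j\ell_j=1$, this gives
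$$q_j^{(k)}=e^{\theta_1k+o(k)},\qquad \ell_j^{(k)}=e^{-\theta_1k+o(k)}\qquad\text{for all }j. \tag{4}$$

Oseledets' theorem gives a basis $e_1,\dots,e_d$ with $|B_ke_i|=e^{\theta_ik+o(k)}$. Write any vector as $v=\sum_ic_{i,k}(v)B_ke_i$. Since $|\det B_k|=1$ and $\sum\theta_i=0$, Cramer's rule yields
$$|c_{i,k}(v)|\le e^{-\theta_ik+o(k)}|v|. \tag{5}$$
For $i\ge2$, the quantity $\langle e_i,\ell^{(0)}\rangle=\langle B_ke_i,\ell^{(k)}\rangle$ tends to zero, so it vanishes. Hence $B_ke_2,\dots,B_ke_d$ span $(\ell^{(k)})^\perp$.

(i) Let $k_*$ be the first level at which all heights exceed $n$. Then $e^{\theta_1k_*}=n^{1+o(1)}$. A *passage of level $k$* is an orbit segment running once through a level-$k$ tower, from bottom to top.

Let $F$ be a floor of tower $j$ at a level $k\le k_*$. The sums of $1_F-|F|$ over the passages of level $k$ form the vector $v$ with entries $v_i=1_{i=j}-\ell_j^{(k)}q_i^{(k)}$. It is orthogonal to $\ell^{(k)}$ and has norm at most $n^{o(1)}$. For $k\le l\le k_*$, the sums over passages of level $l$ form the vector $B_lB_k^{-1}v$. By (4) and (5), its norm is at most
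$$n^{o(1)}e^{\lambda\theta_1(k_*-k)}=n^{o(1)}(n|F|)^\lambda .$$

An orbit segment of length $n$ splits into at most $2\|Z_l\|$ passages of each level $l\in[k,k_*)$ and at most two incomplete passages of level $k$. The incomplete ones contribute at most $n^{o(1)}$. Therefore
$$\big|S_n1_F-n|F|\big|\le n^{o(1)}(1+n|F|)^\lambda$$
uniformly in $F$.

Each level-$k$ floor consists of at most $\|Z_k\|$ floors of the next level. So any interval is a disjoint union of $n^{o(1)}$ floors of levels at most $k_*$ and at most two pieces of level-$k_*$ floors. Each such piece has length less than $1/n$ and is visited at most once in $n$ steps. This proves (i) for indicators of intervals. In general, write $\psi|_Y$ as a difference of monotone functions and integrate over their level sets.

(ii) Suppose that at some stage all heights are comparable to $q$ and all widths to $1/q$. Then $Y$ meets $O(1+q|Y|)$ floors, and each is visited $O(1+n/q)$ times. Thus
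$$S_n1_Y\le C(1+q|Y|)(1+n/q). \tag{6}$$
By the third fact above, for large $n$ we may take $cn/\log^2n\le q\le n$.

(iii) For $\zeta$ of bounded variation, let $v_k(\zeta)_j$ be the mean of $S_{q_j^{(k)}}\zeta$ on the base of tower $j$ at level $k$. This sum oscillates on that base by at most $\operatorname{Var}\zeta$, because the floors are disjoint. Hence $|v_{k+1}-Z_kv_k|\le C\|Z_k\|\operatorname{Var}\zeta$.

Put $\mathcal D_k(\zeta)=c_{2,k}(v_k(\zeta))$. By (5),
$$|\mathcal D_{k+1}(\zeta)-\mathcal D_k(\zeta)|\le e^{-\theta_2k+o(k)}\operatorname{Var}\zeta .$$
Each $\mathcal D_k$ is continuous on $L^1$. So $\mathcal D=\lim\mathcal D_k$ exists and is $L^1$-continuous on sets bounded in $BV$.

The step function whose values on the exchanged intervals are the entries of $e_2$ has mean zero and $\mathcal D=1$. Approximate it in $L^1$ by mean-zero functions in $C_c^\infty((0,1)\setminus\Sigma)$ of uniformly bounded variation. This gives such a function $\zeta$ with $\mathcal D(\zeta)\ne0$. By (5), $|v_k(\zeta)|\ge e^{\theta_2k-o(k)}$.

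Let $R=R_k$ be the height of a tower on which $|v_k(\zeta)_j|$ is largest. On its base, $|S_R\zeta|\ge R^{\lambda-o(1)}$. For $0\le i\le R^{1-\varepsilon}$, part (i) gives
$$|S_R\zeta\circ T^i-S_R\zeta|\le2\sup|S_i\zeta|\le R^{\lambda(1-\varepsilon)+o(1)} .$$
The lower bound therefore persists on the lowest $R^{1-\varepsilon}$ floors, whose total measure is $R^{-\varepsilon+o(1)}$. Since $\varepsilon>0$ is arbitrary, (iii) follows. ∎

The next lemma is a variant of the Khintchine theorem for cylinders in [CFKU]. We also need its property (iii), so we give a direct proof.

**Lemma 2.** *For almost every $T$ there is a sequence of integers $n\to\infty$, each with an open interval $J\subset(0,\frac12)$ and a number $w<0$, such that:*

(i) *the sets $T^iJ$, $0\le i<n$, are disjoint intervals avoiding $\Sigma$, and $n|J|\ge0.9$;*

(ii) *$T^nx=x+w$ on $J$, and $|w|\,n\log n\to0$;*

(iii) *$S_n1_Y\le C(1+n|Y|)$ for every interval $Y$, with $C$ independent of $n$.*

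We call these integers *rigid times*.

*Proof.* Every Rauzy class contains a permutation whose first top letter $\mathsf B$ is also its last bottom letter (Rauzy; see [Vi]). Bottom moves then fix the bottom row and cyclically permute the other top letters. So the class contains a permutation $\pi_*$ whose top row ends in some letter $\mathsf A$ and whose bottom row ends in $\mathsf A\mathsf B$.

At $\pi_*$, interval $\mathsf A$ is translated by $-\ell_{\mathsf B}$. A top move fixes $\pi_*$ and subtracts $\ell_{\mathsf B}$ from $\ell_{\mathsf A}$.

Fix a loop $\Gamma$ at $\pi_*$ with positive matrix. Let $r_1<r_2<\cdots$ be the stopping times at which the Rauzy path completes successive non-overlapping copies of $\Gamma\Gamma$. By the ergodic theorem, $\Gamma\Gamma$ starts at a positive proportion of Zorich times, and each copy overlaps boundedly many others. Hence $r_l$ is reached within $O(l)$ Zorich steps. By (4), the heights at time $r_l$ are $e^{O(l)}$.

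These heights are comparable to each other, because $\Gamma$ is positive. So, given the path up to time $r_l$, the normalized widths $\hat\ell$ at that time have density between two positive constants.

Put $M_l=\lceil l\log(l+1)\rceil$, and consider the event
$$E_l=\{\hat\ell_{\mathsf A}>M_l\hat\ell_{\mathsf B}\text{ at time }r_l\}.$$
It says that the next $M_l$ moves are top moves. Since $\Gamma$ contains a bottom move, $E_l$ is determined by the path up to time $r_{l+1}$. Its conditional probability given the path up to time $r_l$ is at least $c/M_l$, and $\sum1/M_l=\infty$. By Lévy's conditional Borel–Cantelli lemma, almost surely infinitely many $E_l$ occur.

Fix a small $\varepsilon>0$ and let $E_l'=E_l\cap\{\hat\ell_{\mathsf A}+\hat\ell_{\mathsf B}>1-\varepsilon\}$. Under Lebesgue measure on the simplex, the ratio and the sum of two coordinates are independent. So $E'_l$ has conditional probability at least some $c>0$, given $E_l$ and the path up to time $r_l$.

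Fix $l_0$ and put $\Omega=\bigcup_{l\ge l_0}E_l'$. We have shown that almost surely the conditional probability of $\Omega$, given the first $r$ moves, is at least $c$ for infinitely many $r$. By martingale convergence it tends to $1_\Omega$. Thus $\Omega$ has full measure, and almost surely infinitely many $E_l'$ occur.

When $E_l'$ occurs, let $J$ be the interior of the base of tower $\mathsf A$ at time $r_l$. Let $n$ be its height and $w=-\ell_{\mathsf B}$. For small $\varepsilon$ and large $l$, comparability of the heights gives (i). Also $|w|\,n\log n\le Cl/M_l\to0$, which is (ii). At the stage between the two copies of $\Gamma$, all heights are comparable to $n$ and all widths to $1/n$. So (6) gives (iii). ∎

Summing (iii) over dyadic ranges of $\delta$ gives the following bounds. For a rigid time $n$, any $x$, and $0<\rho\le u\le1$, with $\delta_i=\delta(T^ix)$,
$$\sum_{\substack{0\le i<2n\\ \rho\le\delta_i\le u}}\frac1{\delta_i}\le\frac C\rho+Cn\log\frac{2u}\rho,\qquad \sum_{\substack{0\le i<2n\\ \delta_i\ge\rho}}\frac1{\delta_i^2}\le\frac C{\rho^2}+\frac{Cn}\rho. \tag{7}$$

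From now on, $T$ satisfies Lemmas 1 and 2, and $f$ is any asymmetric roof.

## 4. Shearing

Let $t$ be large. Put
$$L=\log t,\qquad Q=t^{(1+\lambda)/2},$$
and let $n$ be any integer with $|n-t|\le Q$. The truncation $\bar f=f\,1_{\{\delta\ge t^{-2}\}}$ satisfies $\|\bar f\|_{BV}\le CL$ and $\int(f-\bar f)\le1/t$. By Lemma 1(i),
$$\sup|S_k\bar f-k|\le Q/2\qquad(0\le k\le3t). \tag{8}$$

**Lemma 3.** *There is a set $\mathcal G\subset I$, a disjoint union of at most $Ct$ intervals $P$, with the following properties.*

(i) *On each $P$ we have $f\le C\log L$. For $0\le i<2n$, the map $T^i$ is a translation on $P$ and $\delta\circ T^i\ge1/(tL)$ there.*

(ii) *On each $P$, the function $\sigma=S_nf'$ satisfies $|\sigma|\ge|\kappa|tL/2$ and $\operatorname{Var}_P\sigma\le CtL$.*

(iii) *$\int_{I\setminus\mathcal G}f\le C(\log L)/L$. If $n$ is a rigid time, then also $|I\setminus\mathcal G|\le C/L$.*

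*Proof.* We first show that, uniformly on $I$,
$$S_n\big(f'1_{\{\delta\ge L^2/t\}}\big)=(\kappa+o(1))\,tL. \tag{9}$$
Fix $\varepsilon\in(0,1)$. By Lemma 1(ii), each dyadic range of $\delta$ between $L^2/t$ and $t^{\varepsilon-1}$ contributes $O(t)$. Together these ranges contribute at most $C\varepsilon tL$, with $C$ independent of $\varepsilon$.

Split $\{\delta\ge t^{\varepsilon-1}\}$ into $O(L)$ intervals $Y$, on each of which $u\le\delta\le2u$ for some $u\ge t^{\varepsilon-1}$. Then $|Y|\le2u$ and $\|f'1_Y\|_{BV}\le C/u$. Lemma 1(i) with $\varepsilon'=\varepsilon(1-\lambda)/2$ gives
$$\Big|S_n(f'1_Y)-n\int_Yf'\Big|\le C_\varepsilon t^{1+\varepsilon'}(tu)^{\lambda-1}\le C_\varepsilon t^{1-\varepsilon'} .$$
By (2), the integral of $f'$ over $\{\delta\ge t^{\varepsilon-1}\}$ is $((1-\varepsilon)\kappa+o(1))L$. Letting $\varepsilon\to0$ proves (9).

Choose $K\ge1$ with $|f'|\le|\kappa|K/(4\delta)$, and define
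$$p=\min\Big\{1,\frac K{tL\delta}\Big\}1_{\{\delta<L^2/t\}},\qquad \mathcal G_0=\{\delta\ge L^{-2}\}\cap\{S_{2n}p<1\}.$$
On $\mathcal G_0$ we have $\delta\circ T^i\ge1/(tL)$ for $0\le i<2n$. The terms of $\sigma$ omitted in (9) total at most $|\kappa|tL/4$ in absolute value there. Hence $|\sigma-\kappa tL|\le|\kappa|tL/3$ on $\mathcal G_0$.

The set $(0,1)\setminus\bigcup_{0\le i<2n}T^{-i}\Sigma$ has $O(t)$ components. In each component, let $P$ be the convex hull of the points of $\mathcal G_0$ that it contains. Let $\mathcal G$ be the union of these hulls.

The functions $\delta\circ T^i$ are concave on each component, so their lower bounds on $\mathcal G_0$ extend to $P$. This gives (i). By (2), $\sigma(x)+Ctx$ is increasing on $P$. Therefore $|\sigma-\kappa tL|\le|\kappa|tL/3+Ct$ on $P$, and $\operatorname{Var}_P\sigma\le CtL$. This gives (ii).

For (iii), note that $\int p\le C(\log L)/(tL)$. By (8),
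$$\int_{\{S_{2n}p\ge1\}}\bar f\le\int\bar f\,S_{2n}p=\int p\sum_{0\le i<2n}\bar f\circ T^{-i}\le C\frac{\log L}L .$$
Both $\int(f-\bar f)$ and $\int_{\{\delta<L^{-2}\}}f$ are $O(1/L)$, so the first claim follows.

Finally, let $n$ be rigid and let $K'$ be a large constant. If $\delta(T^ix)\ge K'/(tL)$ for all $0\le i<2n$, then (7) gives
$$S_{2n}p(x)\le C/K'+C(\log L)/L<1 .$$
The remaining points have measure $O(1/L)$. ∎

Let $\partial$ denote differentiation along the flow. It is skew-symmetric and commutes with every $U_s$.

**Lemma 4.** *Let $g,h\in C_c^1(X^\circ)$, and let $\alpha,\beta$ be finite signed measures on $[0,2L]$. Put*
$$u=\int U_sg\,d\alpha(s),\qquad H=\int U_sh\,d\beta(s),\qquad \mathcal M=\|\alpha\|\,\|\beta\|\,\|g\|_{C^1}\|h\|_{C^1}.$$
*Then, with constants depending only on $T$ and $f$,*
$$\Big|\int_{\mathcal G}\mathcal I\big((U_t\partial u)H\big)\,dx\Big|\le\frac CL\|u\|_\infty\sup_{\mathcal G}\mathcal I|H|+t^{-c}\mathcal M, \tag{10}$$
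$$|\langle U_t\partial u,H\rangle|\le C\frac{\log L}L\big(\|u\|_\infty+\|\partial u\|_\infty\big)\|H\|_\infty+t^{-c}\mathcal M. \tag{11}$$

*Proof.* Write $g[x,s]=g(\phi_s(x,0))$, and likewise for other functions. Extend $g$ and $h$ by zero to the plane. For $x\in P$ and $0\le s\le t+L^2$,
$$g[x,s]=\sum_{0\le k<2n}g\big(T^kx,\;s-S_kf(x)\big).$$
This is a $C^1$ function of $(x,s)$, and locally at most one term is nonzero. By (8), the index of that term satisfies $|k-t|\le Q$ when $s\ge t$, and $k\le Q$ when $s\le L^2$.

Let $\mathcal E(x)$ be the sum of $1/\delta(T^ix)$ over the indices with $0\le i\le Q$ or $|i-t|\le Q$. Then $\mathcal E\ge1$, and $\int_{\mathcal G}\mathcal E\le CQL$ by Lemma 3(i). Applying $\partial_x+\sigma\partial_s$ to the $k$-th term gives $\partial_1g+(S_nf'-S_kf')\partial_2g$. Hence
$$|(\partial_x+\sigma\partial_s)g[x,s]|\le C\|g\|_{C^1}\mathcal E(x)\qquad(t\le s\le t+L^2).$$
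In the same way,
$$|\partial_xh[x,s]|\le C\|h\|_{C^1}\mathcal E(x)\qquad(0\le s\le L^2).$$

Define
$$\Phi(x)=\int_0^{f(x)}u[x,t+y]\,H[x,y]\,dy,\qquad \Psi(x)=\int_0^{f(x)}(\partial u)[x,t+y]\,H[x,y]\,dy .$$
Differentiate $\Phi$, using the last two estimates integrated against $\alpha$ and $\beta$. The boundary term is at most $\mathcal M|f'|\le C\mathcal M\mathcal E$. We obtain
$$|\Phi'+\sigma\Psi|\le C(\log L)\,\mathcal M\,\mathcal E\quad\text{on }\mathcal G .$$
Thus $\int_{\mathcal G}\Psi$ differs from $-\sum_P\int_P\Phi'/\sigma$ by at most $C\mathcal M(\log L)Q/t\le t^{-c}\mathcal M$.

Integration by parts and Lemma 3(ii) give
$$\Big|\int_P\frac{\Phi'}\sigma\Big|\le\sup_P|\Phi|\Big(2\sup_P\frac1{|\sigma|}+\operatorname{Var}_P\frac1\sigma\Big)\le\frac C{tL}\|u\|_\infty\sup_{\mathcal G}\mathcal I|H| .$$
Summing over the $O(t)$ intervals proves (10). For (11), use $f\le C\log L$ on $\mathcal G$, and Lemma 3(iii) on its complement. ∎

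## 5. Proof of the upper bound (a)

Fix $\nu\in(\lambda,1)$ with $\nu\ne1/2$. Take $n=\lfloor t\rfloor$ in §4, and put
$$A_R=\frac1R\int_0^RU_s\,ds,\qquad N(g)=\|g\|_\infty+\sup_{1\le R\le2L}R^{1-\nu}\|A_Rg\|_\infty .$$

**Step 1: a bound for $C^1_c$ functions.** We claim that for $g,h\in C_c^1(X^\circ)$,
$$|\langle U_tg,h\rangle|\le C_\nu N(g)N(h)\frac{\log L}{L^{\min\{1,2-2\nu\}}}+t^{-c}\|g\|_{C^1}\|h\|_{C^1}. \tag{12}$$

Let $A'=-\int_0^1(1-s)U_s\,ds$, so that $\partial A'=1-A_1$. Then
$$\langle U_tg,h\rangle-\langle U_tA_1g,A_1h\rangle=\langle U_t\partial A'g,h\rangle-\langle U_t\partial A_1g,A'h\rangle .$$
Since $\partial A_1=U_1-1$, estimate (11) bounds both terms on the right by $C\|g\|_\infty\|h\|_\infty(\log L)/L$, plus its error term.

Next put $D_R=\frac12(1-U_R)A_R$. Since $A_{2R}=\frac12(1+U_R)A_R$ and $U_R$ is unitary,
$$\langle U_tA_Rg,A_Rh\rangle=\langle U_tA_{2R}g,A_{2R}h\rangle+\langle U_tD_Rg,D_Rh\rangle .$$
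We have $D_Rg=\partial u$ with $u=-\frac R2A_R^2g$. For $1\le R\le L$, estimate (11) bounds the last term by
$$C\frac{\log L}L\,R\,\|A_Rg\|_\infty\|A_Rh\|_\infty\le C\frac{\log L}L\,R^{2\nu-1}N(g)N(h),$$
plus an error of at most $Lt^{-c}\|g\|_{C^1}\|h\|_{C^1}$.

Sum over $R=1,2,4,\dots$ up to $L$. What remains is $\langle U_tA_Rg,A_Rh\rangle$ with $L<R\le2L$, which is at most $N(g)N(h)L^{2\nu-2}$ in absolute value. After decreasing $c$, this proves (12).

**Step 2: regular functions.** Subtracting constants, we may assume that $g$ and $h$ have mean zero. Constants may now depend on $g$, $h$ and $\nu$. Take $r=L^{-2}$ and $\tilde g$ as in (3).

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$\chi_r(x)=\chi\big(\operatorname{dist}(x,\Sigma\cup\{0,1\})/r\big),\qquad g_r=\chi_r(x)\,\chi\Big(\frac yr\Big)\,\chi\Big(\frac{f(x)-y}r\Big)\,\tilde g .$$
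Then $g_r\in C_c^1(X^\circ)$, and
$$\|g_r\|_\infty\le C,\qquad \|g_r\|_{C^1}\le L^C,\qquad \|g-g_r\|_1\le CL^{-2}\log L .$$
The function $\psi=\chi_r\mathcal I\tilde g$ satisfies
$$\|\psi\|_{BV}\le C\log L,\qquad \Big|\int\psi\Big|\le CL^{-2}\log L,\qquad \sup|\mathcal Ig_r-\psi|\le Cr .$$

An orbit arc of duration $R\in[1,2L]$ consists of at most $R/m$ complete vertical fibres and two incomplete ones. The incomplete fibres contribute $O(\log L)$ to the integral of $g_r$. Applying Lemma 1(i) to $\psi$ gives
$$R\,\|A_Rg_r\|_\infty\le C(\log L)\big(R^\nu+RL^{-2}\big)\le C(\log L)R^\nu .$$
So $N(g_r)\le C\log L$, and the same holds for $h_r$. By (12),
$$|\operatorname{Cor}_t(g,h)|\le C(\log L)^3L^{-\min\{1,2-2\nu\}} .$$
If $\lambda<1/2$, choose $\nu<1/2$. Otherwise choose $\nu$ arbitrarily close to $\lambda$. This proves (a). ∎

## 6. Proof of the lower bound (b)

Let $n$ be a large rigid time, with $J$ and $w$ as in Lemma 2.

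**Step 1: a minimum of $S_nf$.** Let $(x_-,x_+)$ be the component of $(0,1)\setminus\bigcup_{0\le i<n}T^{-i}\Sigma$ that contains $J$. It misses the orbit segment $\{T^{-i}a_1:0\le i<n\}$, so its length tends to zero by Lemma 1(i). In particular $x_+<1$. Since $T^n$ translates it by $w<0$, we also have $x_->0$.

Each endpoint therefore reaches $\Sigma$ in fewer than $n$ steps. So $S_nf$ tends to $+\infty$ at both ends and has an interior minimum point $x_*$.

We claim that $x_*$ is at distance at least $c/(n\log n)$ from both ends. Suppose that $v=x_*-x_-\le x_+-x_*$; the other case is symmetric. One of the points $T^ix_*$, $0\le i<n$, equals $a_j+v$ for some $j$, and $f'\le-c/v$ there. At each of the other points, $f'\le C$ unless the nearest point of $\Sigma$ lies to the right. In that case $\delta\ge x_+-x_*\ge0.45/n$. By (7),
$$0=S_nf'(x_*)\le-c/v+Cn\log n ,$$
which proves the claim.

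Put $\rho=c_1/(n\log n)$, with $c_1$ so small that $[x_*-2\rho,x_*+2\rho]\subset(x_-,x_+)$. If $|x-x_*|\le\rho$, then $\delta(T^ix)\ge\rho$ for $0\le i<n$. So (7) gives
$$|S_kf'(x)|\le C/\rho,\qquad |S_kf''(x)|\le C/\rho^2\qquad(0\le k\le n,\ |x-x_*|\le\rho). \tag{13}$$

Set $t=S_nf(x_*)$. Lemma 1(i), applied to $f1_{\{\delta\ge\rho\}}$, gives $|t-n|\le n^{\lambda+o(1)}\le Q$. We may therefore apply §4 to this pair $(t,n)$.

**Step 2: points that almost return at time $t$.** Let $\tau\in(0,m/6)$ be small. Below, $C$ and $c$ do not depend on $\tau$, and $n$ is large in terms of $\tau$. For a small constant $c_2$, define
$$J_\tau=\{x:|x-x_*|\le c_2\sqrt\tau\,\rho\},\qquad F=\bigcup_{0\le i<n}T^iJ_\tau .$$
Recall that $|w|=o(\rho)$. For $x\in J_\tau$ and $0\le i<n$, we have $T^n(T^ix)=T^i(x+w)=T^ix+w$ and
$$S_nf(T^ix)=S_nf(x)+S_if(x+w)-S_if(x). \tag{14}$$
The same identity holds for $f'$. From (13) and $S_nf'(x_*)=0$, we obtain for all $x\in F$
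$$T^nx=x+w,\qquad |S_nf(x)-t|\le\tau,\qquad |S_nf'(x)|\le C\sqrt\tau\,tL. \tag{15}$$
By Lemma 3(ii), $F$ is disjoint from $\mathcal G$ when $\tau$ is small.

Fix a nonzero $\zeta\in C_c^\infty((0,1)\setminus\Sigma)$ with $0\le\zeta\le1$. By Lemma 2(iii), the intervals $T^iJ_\tau$ have bounded overlap. By Lemma 1(i), $S_n(\zeta^2)\ge cn$. Since $w\to0$, it follows that
$$\int_F\zeta(x)\zeta(x+w)\,dx\ge cn|J_\tau|\ge c\sqrt\tau/L. \tag{16}$$

**Step 3: the observable.** Fix $b\in C_c^\infty(-3,3)$ with $b\ge0$, $\int b=1$, and $b>0$ on $[-2,2]$. Define
$$b_\tau(y)=\frac1\tau\,b\Big(\frac{y-m/2}\tau\Big),\qquad h_\tau(x,y)=\zeta(x)b_\tau(y),\qquad g=h_\tau-h_{m/6}.$$
Then $g$ has mean zero and $\mathcal I|g|\le2$. Moreover $g=\partial u$, where $u(x,y)=\int_0^yg(x,s)\,ds$ lies in $C_c^\infty(X^\circ)$ and satisfies $|u|\le1$.

Apply (10) with $\alpha$ and $\beta$ the unit mass at $0$. It shows that the part of $X$ above $\mathcal G$ contributes at least $-C/L-C_\tau t^{-c}$ to $\langle U_tg,g\rangle$.

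Above $I\setminus\mathcal G$ we use
$$(U_tg)\,g\ge(U_th_\tau)h_\tau-(U_th_{m/6})h_\tau-(U_th_\tau)h_{m/6}.$$
The integral of $h_\tau$ along any orbit arc of duration $m$ is at most $2$. So the last two products have integral at most $C$ on each fibre. By Lemma 3(iii), their total integral above $I\setminus\mathcal G$ is at most $C/L$.

The first product is nonnegative. If $x\in F$ and $|y-m/2|\le\tau$, then (15) gives $\phi_t(x,y)=(x+w,y')$ with $|y'-m/2|\le2\tau$. Hence the integral of $(U_th_\tau)h_\tau$ on the fibre over $x\in F$ is at least $c\tau^{-1}\zeta(x)\zeta(x+w)$.

Combining these bounds with (16),
$$L\operatorname{Cor}_t(g,g)\ge c\tau^{-1/2}-C-o(1).$$
Fix $\tau$ so small that $c\tau^{-1/2}>C+1$, and let $n\to\infty$. This proves (b). ∎

## 7. Proof of the lower bound (c)

Assume $\lambda>0$. Now take $\zeta$ from Lemma 1(iii), and put $g(x,y)=\zeta(x)b_{m/6}(y)$. Then $\mathcal Ig=\zeta$, and $g$ has mean zero.

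Fix $\varepsilon>0$. For each large rigid time $n$, choose $R$ among the integers $R_k$ so that
$$R=(\log n)^{1+\varepsilon+o(1)} .$$
Put $W=\int_0^RU_sg\,ds$ and $\psi=S_R\zeta$. We also regard $\psi$ as a function on $X$ independent of $y$. In $L^2(X)$ we have $\|\psi\|_2\ge R^{\lambda-o(1)}$. Since $T^i$ has at most $di$ discontinuities, $\|\psi\|_{BV}\le CR^2$.

**Step 1: $\|W-\psi\|_2=o(\|\psi\|_2)$.** Discard the $x$ for which $\delta(T^ix)<R^{-9}$ for some $0\le i<2R$. They have measure $O(R^{-8})$. Since $f\in L^2$, the part of $X$ above them has measure $O(R^{-4})$. As $|W|+|\psi|\le CR$, this part is negligible.

For the remaining points $(x,y)$ we have $y\le C\log R$. Lemma 1(i), applied to $f1_{\{\delta\ge R^{-9}\}}$, gives $|S_kf(x)-k|\le R^{\lambda+o(1)}$ for $k\le2R$. So the number $k$ of roof crossings in time $R$ satisfies $|k-R|\le R^{\lambda+o(1)}$. Applying Lemma 1(i) to $\zeta$,
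$$W(x,y)=S_k\zeta(x)+O(1)=\psi(x)+O\big(R^{\lambda^2+o(1)}\big).$$
Since $\lambda^2<\lambda$, Step 1 follows.

**Step 2: $\psi$ is almost invariant on a tower.** Let $J'$ be the middle nine tenths of $J$, and let $x_0$ be its centre. Put
$$E=\bigcup_{0\le i<n}T^iJ',\qquad t=S_nf(x_0).$$
Then $|E|\ge0.81$. Let $X_E$ be the part of $X$ above $E$.

The first $n$ iterates of the $|w|$-neighbourhood of $J'$ are disjoint and lie in $\{\delta\ge c/n\}$. So the oscillations of $f$ on them sum to at most $\int_{\{\delta\ge c/n\}}|f'|\le C\log n$. Identity (14) also holds for $x\in J'$. Hence on $E$,
$$T^nx=x+w,\qquad |S_nf(x)-t|\le C\log n,\qquad f(x)\le C\log n .$$
Also $mn\le t\le Cn\log n$, so $\log t\sim\log n$.

For $(x,y)\in X_E$, the point $\phi_t(x,y)$ therefore lies above $T^k(x+w)$ for some $|k|\le C\log n$. By Lemma 1(i) and the choice of $R$,
$$|U_t\psi(x,y)-\psi(x+w)|\le2\sup|S_{|k|}\zeta|\le(\log n)^{\lambda+o(1)}=o(\|\psi\|_2).$$
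Moreover,
$$\int_E|\psi(x+w)-\psi(x)|^2f(x)\,dx\le C(\log n)\,|w|\,\|\psi\|_{BV}^2\to0 .$$
Consequently $\|(U_t\psi-\psi)1_{X_E}\|_2=o(\|\psi\|_2)$.

**Step 3: the tower carries most of the norm.** Apply Lemma 1(i) to $\psi^2f1_{\{\delta\ge n^{-2}\}}$. This function has $BV$ norm at most $(\log n)^C$ and integral $\|\psi\|_2^2-o(1)$. We get
$$\|\psi1_{X_E}\|_2^2=\int_{J'}S_n(\psi^2f)\,dx\ge0.81\,\|\psi\|_2^2-o(1).$$
Use Step 2 on $X_E$ and the Cauchy–Schwarz inequality on its complement. This gives
$$\langle U_t\psi,\psi\rangle\ge\big(0.81-\sqrt{0.19}-o(1)\big)\|\psi\|_2^2\ge\tfrac13\|\psi\|_2^2 .$$
By Step 1,
$$\int_0^R\!\!\int_0^R\operatorname{Cor}_{t+s-s'}(g,g)\,ds\,ds'=\langle U_tW,W\rangle\ge\tfrac14\|\psi\|_2^2\ge R^{2\lambda-o(1)} .$$
So there is $t'\in[t-R,t+R]$ with
$$\operatorname{Cor}_{t'}(g,g)\ge R^{2\lambda-2-o(1)}=(\log t')^{-(1+\varepsilon)(2-2\lambda)-o(1)} .$$
The function $g$ does not depend on $\varepsilon$, which is arbitrary. This proves (c) and completes the proofs of Theorems A and B. ∎
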